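\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\HFL}{\mathit{HFL}}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}

\title[Knot cobordisms, tangle decompositions, and torsion]{Knot cobordisms, tangle decompositions,\\ and torsion in Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Juh\'asz, Miller, and Zemke bounded the change in the torsion order of knot Floer homology along a knot cobordism in terms of its genus and its number of local maxima. We prove a local inequality that contains theirs as a special case. If the cobordism is cut along a trivalent system of spheres, each meeting the knot in at most $2k$ points, then only the genus and the maxima of a single piece enter, up to an error of order $k\lambda$. Here $\lambda$ is at most doubly logarithmic in the rank of knot Floer homology. We construct examples showing that the order $k\lambda$ is optimal.

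The proof rests on a second strengthening of their inequality: a cobordism matches all the long torsion summands of the two knots, with multiplicities and gradings. As applications, we obtain lower bounds on the tree-width and the distortion of a knot.
\end{abstract}

\maketitle

\section{Introduction}

A surface with many critical points may be assembled from many simple parts. In this paper, we show that the torsion order of knot Floer homology responds to the most complicated part of a knot cobordism, rather than to the sum of the parts, and we determine the order of the error in this statement.

For a knot $K$ in $S^3$, choose a decomposition into homogeneous cyclic modules
\[
\HFK^-(K)\cong \bF_2[v]\oplus\bigoplus_i \bF_2[v]/(v^{\ell_i}).
\]
We call the finite summands the \emph{bars} of $K$. The $i$th bar has \emph{length} $\ell_i\ge1$, lies in a single Maslov grading $d_i$, and occupies an interval $[a_i,b_i)$ of Alexander gradings, where $b_i=a_i+\ell_i$. The \emph{torsion order} $\Ord_v(K)$ is the greatest length of a bar, or $0$ if there is none. Juh\'asz, Miller, and Zemke \cite[Theorem~1.2]{JMZ} proved that a connected, oriented cobordism from $K_0$ to $K_1$ of genus $g$ with $M$ local maxima satisfies
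\begin{equation}\label{eq:JMZ}
\Ord_v(K_0)\le\max\{M,\Ord_v(K_1)\}+2g.
\end{equation}

To state our improvement, we record the bars of length greater than $r$ in the Laurent polynomial
\[
P_r(K):=\sum_{\ell_i>r}q^{d_i}.
\]
Inequalities between Laurent polynomials are meant coefficientwise.

\begin{define}
The \emph{K\"unneth exponent} $\lambda(K)$ is the least integer $j\ge0$ for which there is no $d\in\Z$ with $q^d(1+q)^{2^j-1}\le P_0(K)$.
\end{define}

This number is small. It is at most $1$ for L-space knots, and every nontrivial knot satisfies
\begin{equation}\label{eq:loglog}
1\le\lambda(K)\le 1+\log_2\log_2\dim\widehat{\HFK}(K);
\end{equation}
see Section~\ref{sec:HFK}.

\begin{define}
Let $k\ge1$. A \emph{sphere system of width $2k$} for a knot $K_0$ is a finite, possibly empty, family of disjoint $2$-spheres in $S^3$, each meeting $K_0$ transversely in at most $2k$ points, which cuts $S^3$ into \emph{pieces} having at most three boundary spheres each. A cobordism $S\subseteq[0,1]\times S^3$ starting at $K_0$ is \emph{vertical} along the system if it agrees with $[0,1]\times K_0$ near $[0,1]\times\Sigma$ for each of the spheres $\Sigma$.
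\end{define}

For a piece $X$, let $M_X$ be the number of local maxima of $S$ in $[0,1]\times X$. Let $2g_X$ be the number of saddles minus the number of local extrema in $[0,1]\times X$. Thus $M=\sum M_X$ and $g=\sum g_X$. Our main result replaces these sums by a maximum.

\begin{thm}\label{thm:main}
Let $S$ be a connected, oriented knot cobordism from $K_0$ to $K_1$ that is vertical along a sphere system of width $2k$. Then
\[
\Ord_v(K_0)\le\max_X\Big(\max\{M_X,\Ord_v(K_1)\}+2g_X\Big)+(k-1)\big(8\lambda(K_0)+10\big).
\]
\end{thm}

The empty system, with $k=1$, gives inequality~\eqref{eq:JMZ}. The number of pieces does not appear in the bound, so the gain can be arbitrarily large. For a simple illustration, take $K_0=T_{2,2n+1}$ and let $K_1$ be the unknot. The right side of~\eqref{eq:JMZ} is at least $2n$ for every cobordism. Nested four-punctured spheres, with at most one crossing change in each piece, make the right side in Theorem~\ref{thm:main} equal to $20$.

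\subsection{Matching the torsion summands}

Applying~\eqref{eq:JMZ} to one piece after another makes the errors accumulate. To prevent this, we follow all the bars through a cobordism, and not only the longest. Say that two bars are \emph{$g$-close} if they have the same Maslov grading and their intervals $[a,b)$ and $[a',b')$ satisfy $|a-a'|\le g$ and $|b-b'|\le g$.

\begin{thm}\label{thm:matching}
Suppose there is a connected, oriented cobordism from $K_0$ to $K_1$ of genus $g$, with $m$ local minima and $M$ local maxima. Then there is a partial matching between the bars of $K_0$ and those of $K_1$ such that
\begin{enumerate}
\item matched bars are $g$-close;
\item every bar of $K_0$ of length greater than $M+2g$ is matched;
\item every bar of $K_1$ of length greater than $m+2g$ is matched.
\end{enumerate}
\end{thm}

The lengths of $g$-close bars differ by at most $2g$, which gives the following.

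\begin{cor}\label{cor:P}
In the setting of Theorem~\ref{thm:matching}, we have $P_{r+2g}(K_0)\le P_r(K_1)$ for every $r\ge M$.
\end{cor}

Inequality~\eqref{eq:JMZ} is the case $r=\max\{M,\Ord_v(K_1)\}$, in which the right side vanishes. The other cases give information even when the two torsion orders agree.

\begin{cor}
For all knots $K$ and $J$, every concordance from $K\#J$ to $K$ has at least $\Ord_v(J)$ local maxima.
\end{cor}

\begin{proof}
If there are $M$ maxima, then $P_M(K)+P_M(J)\le P_M(K\#J)\le P_M(K)$, by the K\"unneth formula~\eqref{eq:Kunneth} and Corollary~\ref{cor:P}. Hence $P_M(J)=0$.
\end{proof}

\subsection{Tree-width and distortion}

Inequality~\eqref{eq:JMZ} implies the bound $\Ord_v(K)\le\br(K)-1$ on the bridge index \cite[Corollary~1.9]{JMZ}. Our method reaches two quantities that can stay bounded while the bridge index grows. The \emph{tree-width} $\tw(K)$ is the least tree-width of the graph underlying a diagram of $K$, as in \cite{MPSS}. The \emph{distortion} of a closed curve $\gamma\subseteq\mathbb{R}^3$ is the supremum of $d_\gamma(x,y)/|x-y|$, where $d_\gamma$ is the distance along $\gamma$. We write $\delta(K)$ for its infimum over polygonal representatives of $K$.

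\begin{cor}\label{cor:width}
Every knot $K$ satisfies
\[
\Ord_v(K)\le 22\,\lambda(K)\,(\tw(K)+1)\qquad\text{and}\qquad \Ord_v(K)\le 343\,\lambda(K)\,\delta(K).
\]
\end{cor}

For an L-space knot, $\Ord_v(K)$ is the largest gap between consecutive exponents of the Alexander polynomial \cite[Lemma~5.1]{JMZ}. So the tree-width and the distortion of an L-space knot grow at least linearly with this gap.

\subsection{Sharpness}

The main term in Theorem~\ref{thm:main} cannot be lowered for any values of the parameters. In particular, every improvement of~\eqref{eq:JMZ} must use additional data.

\begin{prop}\label{prop:sharp}
For all integers $M,g,r\ge0$, there is a connected, oriented cobordism of genus $g$ with $M$ local maxima such that $\Ord_v(K_1)=r$ and $\Ord_v(K_0)=\max\{M,r\}+2g$.
\end{prop}

One would like the error term to depend on $k$ alone, as it does for L-space knots. We show that this is false, and that $k\lambda$ is the true order of the error.

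\begin{thm}\label{thm:log}
There is a constant $C$ with the following property. For every integer $p\ge1$, there is a sequence of knots $K$ with $\lambda(K)\to\infty$ and
\[
\Ord_v(K)\ge\frac{p\,\lambda(K)}{20},
\]
each having a connected, oriented cobordism to the unknot that is vertical along a sphere system of width at most $Cp$, with $M_X=0$ and $g_X\le Cp^2$ for every piece $X$. When $p=1$, these knots have bounded tree-width.
\end{thm}

Thus the torsion order is unbounded on knots of bounded tree-width, and the factor $\lambda$ in the first inequality of Corollary~\ref{cor:width} is needed. We do not decide whether it is needed in the second. We have not optimized the numerical constants.

\subsection{Previous bounds}

Inequality~\eqref{eq:JMZ} followed work of Alishahi and Eftekhary \cite{AE} on crossing changes, of Zemke \cite{ZRibbon} on ribbon concordance, and of Sarkar \cite{Sarkar} on Khovanov homology. Gong and Marengon \cite{GM} proved a non-orientable analogue, and Guth \cite{Guth} treated ribbon homology cobordisms. Closest to our Lemma~\ref{lem:cut} is Eftekhary's theorem \cite{Eft} that an oriented replacement of a trivial $k$-strand tangle changes the torsion order by at most $k-1$. For ribbon concordances, Theorem~\ref{thm:matching} is essentially contained in \cite{ZRibbon} and \cite[Section~6]{JMZ}.

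The Floer-theoretic input to Theorem~\ref{thm:matching} is the doubling relation of \cite{JMZ}. The algebraic step is a variant of the stability theorem for persistence barcodes (see \cite{BL}), and we adapt Bjerkevik's proof of that theorem \cite{Bj}. Our use of the K\"unneth formula is related to Krcatovich's proof that L-space knots are prime \cite{Krc}.

Pardon \cite{Pardon} proved that $\delta(T_{p,q})\ge\min\{p,q\}/160$. Corollary~\ref{cor:width} recovers this with a worse constant, and uses his idea of cutting a curve along boxes. Other lower bounds on distortion appear in \cite{GG,BCTT}. De Mesmay, Purcell, Schleimer, and Sedgwick \cite{MPSS} bounded tree-width from below using bridge spheres and essential planar surfaces. The examples in Theorem~\ref{thm:log} realize a combinatorial phenomenon studied by de Berg, Jansen, and Mukherjee \cite{BJM}: in a graph of bounded tree-width, passing from one vertex cover to another may require logarithmically many extra vertices. The count that we use to detect this is familiar from isoperimetry in trees; see \cite{HY}.

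\section{Background on knot and link Floer homologies}

\subsection{Knot Floer homology and cobordism maps}\label{sec:HFK}

We use the conventions of \cite{JMZ}. The variable $v$ preserves the Maslov grading $\mathrm{gr}_{\mathbf w}$ and raises the Alexander grading by one. The free summand of $\HFK^-(K)$ lies in Maslov grading $0$. Mirroring preserves $\Ord_v$, and $\Ord_v(T_{n,n+1})=n-1$ by \cite[Corollary~5.3]{JMZ}.

The complex of a connected sum is the tensor product of the complexes over $\bF_2[v]$ \cite[Theorem~7.1]{OSKnots}. Two bars of lengths $\ell,\ell'$ in gradings $d,d'$ therefore produce two bars of length $\min\{\ell,\ell'\}$, in gradings $d+d'$ and $d+d'+1$. Hence
\begin{equation}\label{eq:Kunneth}
P_r(K\#K')=P_r(K)+P_r(K')+(1+q)P_r(K)P_r(K').
\end{equation}

If $K$ is nontrivial, then $P_0(K)\neq0$, so $\lambda=\lambda(K)\ge1$ and $q^d(1+q)^{2^{\lambda-1}-1}\le P_0(K)$ for some $d$. The number of bars is $(\dim\widehat{\HFK}(K)-1)/2$, so setting $q=1$ gives~\eqref{eq:loglog}. We also see that
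\begin{equation}\label{eq:span}
2^{\lambda(K)-1}\le\#\{d:\widehat{\HFK}_d(K)\ne0\}.
\end{equation}
The complex of an L-space knot is a staircase or its dual (see \cite[Section~5]{JMZ}), so the Maslov gradings of its bars all have the same parity. Thus $\lambda\le1$ for such knots.

The following is the doubling relation \cite[Proposition~4.1]{JMZ}, applied to a cobordism and to its reverse, together with the grading formula \cite[Theorem~1.4]{ZGradings}.

\begin{prop}\label{prop:doubling}
In the setting of Theorem~\ref{thm:matching}, there are $\bF_2[v]$-linear maps
\[
F\colon\HFK^-(K_0)\to\HFK^-(K_1)\quad\text{and}\quad H\colon\HFK^-(K_1)\to\HFK^-(K_0),
\]
each preserving the Maslov grading and raising the Alexander grading by $g$, such that
\[
v^M HF=v^{M+2g}\cdot\mathrm{id}\qquad\text{and}\qquad v^mFH=v^{m+2g}\cdot\mathrm{id}.
\]
\end{prop}

\subsection{Grid complexes of links}

This subsection is needed only for Theorem~\ref{thm:log}. Let $L=L_1\cup\dots\cup L_\ell$ be an oriented link, and let $G$ be a grid diagram of its mirror $\overline L$. Let $C(G)$ be the complex over $\bF_2$ generated by the grid states, whose differential counts the empty rectangles that contain no $X$-marking. It is graded by $M_{\mathbb X}$ and does not depend on the $O$-markings. Its homology is that of a torus, up to a shift. We call the nonzero class of lowest degree the \emph{bottom class}.

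The Alexander gradings $A_i$ of \cite{MOST} define functions
\begin{equation}\label{eq:s}
s_i:=-A_i+\tfrac12\lk(L_i,L\setminus L_i)\in\Z
\end{equation}
on states, and the differential does not increase any of them. We call $(s_1,\dots,s_\ell)$ the \emph{level}, and compare levels coordinatewise. We use four facts.

\begin{enumerate}[label=(G\arabic*),leftmargin=*]
\item\label{G1} There is a filtered complex $C(L)$, depending only on $L$, such that $C(G)$ is filtered homotopy equivalent to the direct sum of $C(L)$ and shifted copies of $C(L)$, each raised in degree. The complex $C(L)$ has a filtered basis indexed by a homogeneous basis of $\widehat{\HFL}(\overline L)$, with levels given by~\eqref{eq:s}. For a knot, $\bigoplus_tH_*(C(K)_{\le t})$ is $\HFK^-(\overline K)$, with $v$ induced by inclusion. See \cite{MOS,MOST}, with the two kinds of markings interchanged.

\item\label{G2} A transverse representative of $L$ gives a cycle in $C(L)$ that represents the bottom class and has level at most $\big(-\frac12(\slk(L_i)+1)\big)_i$. Here $\slk(L_i)$ is the self-linking number of $L_i$ on its own. The cycle is the image of the state $\mathbf z^+$, whose gradings are computed in \cite[Theorem~7.1]{OST}. The assertion that $\mathbf z^+$ represents the bottom class involves only the $X$-markings, so it follows from the case of knots \cite[Theorems~1.1 and~1.5]{OST}.

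\item\label{G3} Suppose $L'$ is obtained from $L$ by an oriented band joining $L_1$ to $L_2$. Then there are grids $G$ and $G'$ that differ only by exchanging two $O$-markings in a $2\times2$ block \cite[Section~8.3]{OSS}. So $C(G)=C(G')$ as complexes. The levels of the unaffected components agree, and the level $s'$ of the new component satisfies
\[
s'-s_1-s_2+\lk(L_1,L_2)\in\{0,1\}
\]
on every state. Indeed, $\sum_iA_i=\frac12(M_{\mathbb O}-M_{\mathbb X}-N+\ell)$ on a grid of size $N$, and the exchange alters $M_{\mathbb O}$ by $\pm1$ and lowers $\ell$ by one.

\item\label{G4} Suppose that no component of $L$ is a split unknot. Let $\bigcup_{i\in I}L_i$ bound a connected, oriented surface $R$ that meets the other components transversely in $\nu\ge\chi(R)$ points. Then every Alexander grading in the support of $\widehat{\HFL}(\overline L)$ satisfies
\[
2\,\Big|\sum_{i\in I}A_i\Big|\le\nu-\chi(R)+|I|.
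\]
This is one inequality in the Thurston norm theorem \cite[Theorem~1.1]{OSNorm}.
\end{enumerate}

\section{Knot cobordisms and torsion summands}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Restrict the maps of Proposition~\ref{prop:doubling} to the torsion submodules in one Maslov grading. Let $x_i$ generate the bar $[a_i,b_i)$ of $K_0$, and let $y_j$ generate the bar $[a_j',b_j')$ of $K_1$. Write
\[
F(x_i)=\sum_j f_{ji}\,v^{a_i+g-a_j'}y_j,\qquad H(y_j)=\sum_l h_{lj}\,v^{a_j'+g-a_l}x_l,
\]
with coefficients in $\bF_2$. A coefficient is taken to be zero if its term vanishes or has a negative exponent. If $f_{ji}\ne0$, then $a_j'\le a_i+g$. Also $b_j'\le b_i+g$, because $v^{b_i-a_i}x_i=0$. The same reasoning applies to $H$, so $h_{lj}f_{ji}\ne0$ implies
\begin{equation}\label{eq:between}
a_l-g\le a_j'\le a_i+g\qquad\text{and}\qquad b_l-g\le b_j'\le b_i+g.
\end{equation}

Let $I$ be any set of bars of $K_0$ of length greater than $M+2g$, ordered so that $a_i+b_i$ is nondecreasing. Let $I'$ be the set of bars of $K_1$ that are $g$-close to a member of $I$. We claim that $|I'|\ge|I|$.

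Fix $i\le l$ in $I$. Then $a_i\le a_l$ or $b_i\le b_l$, and in either case $a_i+M+2g<b_l$. Hence $v^{M+2g+a_i-a_l}x_l\neq0$ whenever the exponent is nonnegative. If the exponent is negative, then $i\neq l$ and all products $h_{lj}f_{ji}$ vanish by~\eqref{eq:between}. Comparing coefficients of $x_l$ in $v^MHF(x_i)=v^{M+2g}x_i$ therefore gives
\begin{equation}\label{eq:triangular}
\sum_jh_{lj}f_{ji}=\delta_{li}\qquad\text{for } i\le l.
\end{equation}

Only indices $j\in I'$ contribute to this sum. To see this, suppose that~\eqref{eq:between} holds and that $a_i\le a_l$; the case $b_i\le b_l$ is symmetric. Then $a_j'$ is within $g$ of both $a_i$ and $a_l$, and
\[
b_i-b_l\le a_l-a_i\le2g.
\]
If $b_j'\le b_l+g$, then bar $j$ is $g$-close to bar $l$. Otherwise $b_j'>b_l+g\ge b_i-g$, and bar $j$ is $g$-close to bar $i$.

By~\eqref{eq:triangular}, the product of the $I\times I'$ matrix $(h_{lj})$ and the $I'\times I$ matrix $(f_{ji})$ is triangular with ones on the diagonal. This proves the claim.

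Hall's theorem now gives a matching of $g$-close bars that covers all bars of $K_0$ of length greater than $M+2g$. The relation for $FH$ likewise gives one that covers all bars of $K_1$ of length greater than $m+2g$. In a bipartite graph, if a set of vertices on one side and a set on the other side can each be covered by a matching, then a single matching covers both \cite{MD}. This completes the proof.
\end{proof}

\begin{rem}
No information about torsion is lost in passing from Proposition~\ref{prop:doubling} to Theorem~\ref{thm:matching}. Given a matching, set $F(x_i)=v^{a_i+g-a_j'}y_j$ and $H(y_j)=v^{a_j'+g-a_i}x_i$ on matched pairs, and let both maps vanish on unmatched bars. These maps satisfy both relations.
\end{rem}

\section{Sphere systems and the local inequality}

Throughout this section, put $c=k-1$. To \emph{trivialize} a tangle of arcs in a ball is to replace it by any trivial tangle that joins the same pairs of endpoints. This operation takes oriented knots to oriented knots.

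\begin{lem}\label{lem:cut}
Suppose a sphere meets a knot $K$ in $2n$ points, where $1\le n\le k$. Let $K'$ and $K''$ be obtained by trivializing $K$ on one side of the sphere and on the other side, respectively. Then
\begin{align}
\Ord_v(K)&\le\max\{\Ord_v(K'),\Ord_v(K'')\}+2c,\label{eq:cut1}\\
P_{r+2c}(K'\#K'')&\le P_r(K)\qquad\text{for every } r\ge c.\label{eq:cut2}
\end{align}
\end{lem}

\begin{proof}
Write $K=T_1\cup T_2$, and let $U_i$ be the trivial tangle that replaces $T_i$. Then $K'=T_1\cup U_2$ and $K''=U_1\cup T_2$. The knot $J=U_1\cup U_2$ has bridge index at most $n$, so $\Ord_v(J)\le c$.

Draw $K$ with $T_1$ above $T_2$, joined by vertical strands numbered $1,\dots,2n$ from left to right. Draw $J$ in the same way, rotate it by $\pi$ in the plane, and put it to the right of $K$. The two strands numbered $2n$ are now adjacent and oppositely oriented, so we can join them by an oriented band. After this, the same holds for the strands numbered $2n-1$, and so on. All $2n$ bands together turn $K\sqcup J$ into $K'\sqcup K''$. After the first band we have $K\#J$, and before the last we have $K'\#K''$.

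These two knots are therefore joined by a cobordism of genus $n-1\le c$ without local extrema. Apply Corollary~\ref{cor:P} in both directions. By~\eqref{eq:Kunneth}, we have $\Ord_v(K)\le\Ord_v(K\#J)$, and $P_r(K\#J)=P_r(K)$ for $r\ge c$. The two inequalities follow.
\end{proof}

Now fix a sphere system of width $2k$ for $K$. If a sphere misses $K$, we discard it together with all spheres on its empty side. So we may assume that every sphere meets $K$. For each side of each sphere, choose a trivialization of the tangle on that side.

The pieces are the vertices of a tree of valence at most three, whose edges are the spheres. For a subtree $Y$, let $K_Y$ be the knot obtained by inserting the chosen trivial tangles in the balls complementary to the union of the pieces in $Y$. In particular, each piece $X$ has a knot $K_X$. If deleting an edge splits $Y$ into $Y'$ and $Y''$, then Lemma~\ref{lem:cut} applies to $K_Y$, $K_{Y'}$, and $K_{Y''}$. The main technical result is as follows.

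\begin{prop}\label{prop:local}
Let $a=\max_X\Ord_v(K_X)$, where $X$ runs over the pieces. Then
\[
a\le\max\{\Ord_v(K),c\}+6c\qquad\text{and}\qquad \Ord_v(K)\le\max\{a,c\}+8c\,\lambda(K).
\]
\end{prop}

\begin{proof}
Equations~\eqref{eq:Kunneth} and~\eqref{eq:cut2} give $\Ord_v(K')\le\max\{\Ord_v(K),c\}+2c$. We reach $K_X$ from $K$ by at most three trivializations, which proves the first inequality.

Next, suppose that a subtree $Y$ has $N:=\Ord_v(K_Y)>a+6c$. We claim that some edge splits $Y$ into $Y'$ and $Y''$ with
\begin{equation}\label{eq:balanced}
\Ord_v(K_{Y'})\ge N-6c\qquad\text{and}\qquad\Ord_v(K_{Y''})\ge N-6c.
\end{equation}
If not, orient each edge of $Y$ away from a side of torsion order less than $N-6c$. Let $X$ be a sink. Cutting off the branches at $X$ one at a time, and using~\eqref{eq:cut1} at most three times, we find that $K_X$ or the knot of one of these branches has torsion order at least $N-6c$. Both are impossible, which proves the claim.

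We now show by induction on $j$ that, for every subtree $Y$ and every $r\ge\max\{a,c\}$,
\begin{equation}\label{eq:induction}
\Ord_v(K_Y)>r+8cj\quad\Longrightarrow\quad P_r(K_Y)\ge q^d(1+q)^{2^j-1}\ \text{ for some } d.
\end{equation}
The case $j=0$ is immediate. Suppose that $\Ord_v(K_Y)>r+8c(j+1)$, and split $Y$ as in~\eqref{eq:balanced}. Both sides have torsion order greater than $(r+2c)+8cj$, so the inductive hypothesis applies to them with $r+2c$ in place of $r$. By~\eqref{eq:cut2} and~\eqref{eq:Kunneth},
\[
P_r(K_Y)\ge(1+q)\,P_{r+2c}(K_{Y'})\,P_{r+2c}(K_{Y''})\ge q^{d}(1+q)^{2^{j+1}-1}
\]
for some $d$. This proves~\eqref{eq:induction}.

Finally, take $Y$ to be the whole tree, $r=\max\{a,c\}$, and $j=\lambda(K)$. Since $P_r(K)\le P_0(K)$, the conclusion of~\eqref{eq:induction} fails. Hence so does its hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Discarding the spheres that miss $K_0$ does not change the counts in the remaining pieces, because $S$ is connected. The spheres also form a system for $K_1$.

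Fix a piece $X$. Extend $S\cap([0,1]\times X)$ by the products of $[0,1]$ with the trivial tangles used to form $(K_0)_X$. This gives a cobordism from $(K_0)_X$ to a link. It is connected: unless $X=S^3$, every component of $S\cap([0,1]\times X)$ contains a vertical arc, and hence meets $(K_0)_X$.

Regard the trivial tangle in each complementary ball as a coherently oriented braid on at most $k$ strands. Inserting a crossing in a braid is an oriented band move, and it leaves the tangle trivial. After at most $c$ such moves, the tangle joins the same pairs of endpoints as $K_1$ does in that ball. We obtain a connected cobordism from $(K_0)_X$ to a knot $(K_1)_X$, with $M_X$ local maxima and genus at most $g_X+3c/2$.

Proposition~\ref{prop:local}, applied to $K_1$, gives $\Ord_v((K_1)_X)\le\Ord_v(K_1)+7c$. By~\eqref{eq:JMZ},
\[
\Ord_v((K_0)_X)\le\max\{M_X,\Ord_v(K_1)\}+2g_X+10c.
\]
The maximum of the right side over $X$ is at least $c$, since $\sum g_X\ge0$. The theorem now follows from Proposition~\ref{prop:local} applied to $K_0$.
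\end{proof}

\section{Tree-width and distortion}

Call a piece $X$ \emph{flat} if $K\cap X$ lies in a $2$-sphere $E\subseteq S^3$ that meets each boundary sphere of $X$ transversely in one circle.

\begin{lem}\label{lem:flat}
If $K$ has a sphere system of width $2k$ whose pieces are flat, then $\Ord_v(K)\le11k\lambda(K)$.
\end{lem}

\begin{proof}
We may assume that $K$ is nontrivial, so $\lambda(K)\ge1$. To form $K_X$, choose trivial tangles in the halves of the complementary balls that lie on one side of $E$. Push the arcs of $K\cap X$, of which there are at most $3k$, to the other side. Then $E$ is a bridge sphere for $K_X$, so $\Ord_v(K_X)\le3k-1$. Proposition~\ref{prop:local} gives $\Ord_v(K)\le3k+8k\lambda(K)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:width}]
It is shown in \cite[Sections~2.1 and~3]{MPSS} that $K$ has a sphere system of width $4(\tw(K)+1)$ whose pieces are balls containing trivial tangles, or thrice-holed $3$-spheres containing flat tangles. Lemma~\ref{lem:flat} gives the first inequality.

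For the second, let $\gamma$ be a polygonal representative of distortion $\delta$, and let $Q$ be a rectangular box with longest side $\ell$. Any two points of $\gamma\cap Q$ are within distance $\sqrt3\,\delta\ell$ along $\gamma$, so $\gamma\cap Q$ has length at most $2\sqrt3\,\delta\ell$. By averaging, some generic plane perpendicular to the longest side, and passing through its middle third, meets $\gamma\cap Q$ in at most $6\sqrt3\,\delta$ points.

Start with a box containing $\gamma$ in its interior, and cut repeatedly along such planes. Each face of each box lies in an earlier cut or in the original boundary. So the boundary of every box meets $\gamma$ in at most $36\sqrt3\,\delta$ points. The diameters tend to zero, and we stop when each uncut box meets $\gamma$ within two consecutive edges. Shrink all the boxes slightly, the later ones more than the earlier ones. Their boundaries form a sphere system with $k\le18\sqrt3\,\delta$.

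The outermost piece misses $\gamma$, and in each innermost piece $\gamma$ lies in a plane. Any other piece is a regular neighborhood of three disks with a common boundary circle, and it meets $\gamma$ in short arcs transverse to these disks. Fix two points of the circle, and join them in each disk by an arc through all the points of $\gamma$ in that disk. Each pair of arcs bounds a disk in one of the three complementary balls. These three new disks form a sphere, which may be chosen to contain the short arcs. So all the pieces are flat, and
\[
\Ord_v(K)\le198\sqrt3\,\delta\,\lambda(K)\le343\,\delta\,\lambda(K).\qedhere
\]
\end{proof}

\section{Sharpness}

\subsection{The main term}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Put $N=\max\{M,r\}$ and $n=N+2g+1$. In the braid group on $n$ strands, let
\[
\alpha=(\sigma_1\cdots\sigma_{n-1})^{n+1}\qquad\text{and}\qquad\beta=(\sigma_1\cdots\sigma_{2g}\,\alpha)^{-1}.
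\]
The closure $\widehat\alpha$ is $T_{n,n+1}$. The product of the cycles $(1\,2\cdots n)$ and $(1\,2\cdots 2g+1)$ is an $n$-cycle, so $\widehat\beta$ is also a knot. Thus $K=\widehat\alpha\#\widehat\beta$ has $\Ord_v(K)\ge n-1$.

Two closed $n$-braids drawn side by side are turned into the closure of their product by $n$ nested oriented bands, the first of which forms the connected sum. Hence $n-1$ bands turn $K$ into $\widehat{\alpha\beta}$, which is the unlink of $N+1$ components. Capping off $N$ of these gives a genus $g$ cobordism from $K$ to the unknot with $N$ maxima. By~\eqref{eq:JMZ}, we have $\Ord_v(K)=N+2g$.

If $M\ge r$, take the connected sum of this cobordism with $[0,1]\times T_{r+1,r+2}$. If $M<r$, choose $N=r$ of the dual bands that connect the components of the unlink. They produce a ribbon knot $K_1$ with $\Ord_v(K_1)\le r$. It is joined to $K$ by the other $2g$ bands, so $\Ord_v(K_1)=r$ by~\eqref{eq:JMZ}. Add $M$ cancelling pairs of saddles and maxima to this last cobordism.
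\end{proof}

\subsection{Links associated with trees}

To prove Theorem~\ref{thm:log}, we build a link with two transverse representatives whose cycles become homologous only at a high filtration level.

Identify $S^3\setminus\{z_1=0\}$ with $\mathbb C\times S^1$ by $\zeta=z_2/|z_1|$ and $\theta=\arg z_1$. If $\zeta=\rho e^{i\varphi}$, then the standard contact structure is the kernel of $d\theta+\rho^2d\varphi$.

Let $\Gamma$ be a tree with at least one edge, with bipartition $V_0\sqcup V_1$. Draw it in $\mathbb C$ with its vertices on the unit circle and its edges as non-crossing chords. For an edge $e$, let $\tau_e$ be the pure braid, supported near $e$, in which the two endpoints make one clockwise full twist. We can realize $\tau_e$ by keeping either endpoint fixed, while the other travels along $e$, around it, and back.

Order the edges at each vertex $x$ as their other endpoints are met on going clockwise around the circle from $x$. Let $\beta$ be the product of all the $\tau_e$, in an order that extends these local orders. Because $\Gamma$ is a tree, such an order exists. For the same reason, given $\varepsilon\in\{0,1\}$, it can be chosen so that the edges at each vertex of $V_\varepsilon$ are consecutive. Twists on disjoint edges commute, so $\beta$ is independent of the choice.

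Let $L_\Gamma\subseteq\mathbb C\times S^1$ be the closure of $\beta^2$. Orient the strands of $V_0$ by increasing $\theta$, and those of $V_1$ by decreasing $\theta$. Given positive integer weights $w(x)$, let $L$ be obtained by replacing the component of each vertex $x$ by $w(x)$ zero-framed parallel \emph{copies}. Copies of adjacent vertices have linking number $2$, and all other linking numbers vanish.

\begin{lem}\label{lem:transverse}
For each $\varepsilon\in\{0,1\}$, the link $L$ has a transverse representative in which the copies of vertices in $V_\varepsilon$ have self-linking number $-3$, and the other components have self-linking number $-1$.
\end{lem}

\begin{proof}
Let $\varepsilon=1$, and group the factors of $\beta$ by the vertices $y\in V_1$. The group at $y$ is the braid in which $y$ runs once clockwise along the unit circle, passing just outside its neighbors and just inside the other vertices, while all other strands stay fixed. Perturb it so that $y$ also moves, very slowly, at all other times.

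Then $d\varphi>0$ everywhere along the oriented strands of $V_1$, and the strands of $V_0$ are stationary. After dilating $\mathbb C$ by a large factor $R$, the form $d\theta+\rho^2d\varphi$ is positive on every strand.

A stationary strand is transversely isotopic to $\{0\}\times S^1$, so it has self-linking number $-1$. A moving strand, taken on its own, is transversely isotopic to $t\mapsto(Re^{2it},-t)$, by linear interpolation of $\rho$ and $\varphi$. This curve is the closure of the $2$-braid $\sigma_1^{-1}$ about the axis $\zeta=0$, so it has self-linking number $-3$. Small translates in $\mathbb C$ give the parallel copies.

For $\varepsilon=0$, group the factors by $V_0$ and apply the orientation-preserving diffeomorphism $(\zeta,\theta)\mapsto(\overline\zeta,-\theta)$ of $S^3$. The same argument then applies.
\end{proof}

\begin{lem}\label{lem:support}
The level of every basis element of $C(L)$ satisfies $s_a\ge0$ for each component $a$, and $s_a+s_b\ge1$ whenever $a$ and $b$ are copies of adjacent vertices.
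\end{lem}

\begin{proof}
First consider $L_\Gamma$. Realize the twists at a vertex $x$ by keeping $x$ fixed. The outward ray from $x$ sweeps out a disk bounded by the component of $x$, and each twist at $x$ crosses this disk once. Similarly, an edge $e$, carried along by the twists $\tau_e$, sweeps out an annulus whose oriented boundary consists of the components of its endpoints. Realize the twists on the edges that meet $e$ by keeping the common vertex fixed. Each of them then crosses the annulus once.

For both surfaces, every other component meets the surface in a number of points equal to its linking number with the boundary. This remains true in $L$, for a disk bounded by $a$ and an annulus bounded by $a\cup b$. Indeed, a copy parallel to $a$ misses the disk. Since the annulus has framing $-2$, a copy parallel to $a$ or $b$ can be arranged to meet it twice.

Apply~\ref{G4}. If the disk is met $\nu$ times, then $|A_a|\le\nu/2$ and $s_a=-A_a+\nu/2\ge0$. If the annulus is met $\nu$ times, then $|A_a+A_b|\le\nu/2+1$ and
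\[
s_a+s_b=-A_a-A_b+\nu/2+\lk(a,b)\ge1.\qedhere
\]
\end{proof}

We will join the components by bands, using the following standard observation.

\begin{lem}\label{lem:bands}
Fix a transverse representative of a link, and disjoint oriented bands that join its components along a forest. Suppose that the components in each tree of the forest have pairwise linking number zero. If sufficiently many left-handed full twists are added to each band, then the resulting link has a transverse representative in which $\slk+1$ of each component is the sum of $\slk+1$ over the components joined to form it.
\end{lem}

\begin{proof}
Take a Legendrian approximation, so that $\slk=\mathrm{tb}-\mathrm{rot}$. Isotope the core of each band to a Legendrian arc joining a downward cusp to an upward cusp of the front. Replace these cusps by two nearby vertical translates of the arc; this is a Legendrian band sum, as in \cite{DG}. Counting crossings and cusps shows that it raises the total Thurston--Bennequin number by one and preserves the total rotation number. The Legendrian band differs from the given band by full twists, and stabilizing its core adds one left-handed full twist. So every sufficiently large number of left-handed twists is realized.
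\end{proof}

\subsection{The error term}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Let $m\ge1$, and let $T$ be the complete binary tree of height $h=10m$. It has $n=2^{h+1}-2$ edges. Form $\Gamma$ by adding a midpoint to each edge. Let $V_0$ consist of the vertices of $T$, and $V_1$ of the midpoints. Give $x\in V_0$ the weight $p\deg(x)$, and each midpoint the weight $2p$. Both $V_0$ and $V_1$ then have total weight $N:=2np$.

Place the vertices of $\Gamma$ counterclockwise on the circle in depth-first order. At every vertex other than the root, the edge to its parent then comes first in the local order. Let $L$ be the resulting link. All implied constants below are absolute.

\smallskip
\emph{Step 1: a diagram of $L$.} We may place the two twists of each edge an angle $\pi$ apart in $\theta$, and the twists of the $i$th edge at a vertex an angle $(i-1)\pi/3$ after those of the first. Indeed, shrinking the angle $\pi/3$ returns us to the closure of $\beta^2$.

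For each non-root vertex $x$ of $T$, choose a chord, prolonged by outward rays, that cuts off $x$ and its descendants and crosses only the edge of $\Gamma$ from $x$ to its parent. Choose these lines to be disjoint. Each sweeps out a sphere meeting $L_\Gamma$ in four points. Up to rotation in $\theta$, the tangle inside this sphere depends only on the height of $x$. It is obtained by inserting two copies of the tangle of the preceding height into a fixed pattern.

Fix diagrams of the pattern, the innermost tangle, and the outermost piece. They give a diagram of $L_\Gamma$ that is cut by disjoint circles into $O(2^h)$ regions, each with at most three boundary circles and $O(1)$ crossings. Each component visits $O(1)$ regions, and so has bounded writhe. Passing to zero-framed copies gives a diagram of $L$ with $O(p)$ points on each circle and $O(p^2)$ crossings in each region.

\smallskip
\emph{Step 2: the knot and the cobordism.} Join consecutive copies of each vertex by short bands. Join one copy of each vertex of $\Gamma$ to one copy of its grandparent, when it has one, and join the two children of the root in the same way. These bands form two trees, one for $V_0$ and one for $V_1$. Twist them enough that Lemma~\ref{lem:bands} applies to both representatives of Lemma~\ref{lem:transverse}. We obtain a two-component link $L'=L_0'\cup L_1'$. By~\ref{G2}, the bottom class of $C(L')$ is represented by cycles
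\[
\xi_0\ \text{ of level at most } (N,0)\qquad\text{and}\qquad\xi_1\ \text{ of level at most }(0,N).
\]
Let $K$ be obtained by joining $L_0'$ to $L_1'$ with one more band in the outermost region.

Each band can be drawn within $O(1)$ regions, near the components that it joins. Thus the diagram of $K$ still has $O(p)$ points on each circle. Each region contains $O(p)$ twist regions of bands, and $O(p^2)$ other crossings. Cap off the circles above and below the diagram to obtain a sphere system of width $O(p)$.

Remove each twist region by cutting its band, untwisting, and rejoining it. Then unknot the diagram by crossing changes. Each of these operations uses two oriented band moves within one piece. This gives a vertical cobordism to the unknot with $M_X=0$ and $g_X=O(p^2)$.

When $p=1$, subdivide the diagram at its points on the circles, and omit the interior crossings of each twist region. The vertices in the closed regions form the bags of a tree decomposition of bounded width. Each chain of bigons can be restored using a path of bags of bounded size. So $\tw(K)$ is bounded.

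\smallskip
\emph{Step 3: the possible levels.} For $Z\subseteq V_0$, let $z(Z)=\sum_{x\in Z}\deg(x)$, and let $\partial Z$ be the set of edges of $T$ with exactly one end in $Z$. Let $E\subseteq\Z^2$ be the upward closed set of pairs $(t_0,t_1)$ such that, for some $Z$,
\begin{equation}\label{eq:E}
t_0\ge N-p\,z(Z)\qquad\text{and}\qquad t_1\ge p\,z(Z)+p\,|\partial Z|.
\end{equation}

Given a basis element of $C(L)$, let $t_\varepsilon$ be the sum of its levels $s_a$ over the copies of vertices in $V_\varepsilon$. Then $(t_0,t_1)\in E$. To see this, let $Z$ be the set of vertices in $V_0$ having a copy $a$ with $s_a=0$. By Lemma~\ref{lem:support}, the level is at least $1$ on every copy of a vertex in $V_0\setminus Z$, and on every copy of a midpoint adjacent to $Z$. There are $(z(Z)+|\partial Z|)/2$ such midpoints, which gives~\eqref{eq:E}.

The components joined to form each $L_\varepsilon'$ have linking number zero. Repeated use of~\ref{G1} and~\ref{G3} therefore gives a chain map $C(L')\to C(L)$ that preserves the bottom class and does not increase $(t_0,t_1)$. It must annihilate every basis element whose level is outside $E$. Pulling back a cocycle that is nonzero on the bottom class, we obtain a cocycle $\psi$ on $C(L')$ such that $\psi(\xi_0)=1$ and $\psi$ vanishes on all basis elements with level outside $E$.

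We claim that there is an integer $\sigma$ with
\begin{equation}\label{eq:wall}
0<\sigma\le N\qquad\text{and}\qquad(N+pm-\sigma,\ \sigma)\notin E.
\end{equation}
If $(N+pm-\sigma,\sigma)$ satisfies~\eqref{eq:E}, then $|\partial Z|\le m$ and $0\le\sigma-p\,z(Z)\le pm$. The indicator function of $Z$ is a constant, $0$ or $1$, plus a signed sum of the indicator functions of the subtrees below the edges in $\partial Z$. The function $z$ takes only $h$ values on such subtrees. So sets with $|\partial Z|\le m$ give at most
\[
2\binom{2h+m}{m}\le2(21e)^m<2\cdot58^m
\]
values of $z(Z)$. Hence at most $2(pm+1)58^m$ values of $\sigma$ are excluded. This is less than $N=2p(2^{10m+1}-2)$, proving the claim.

\smallskip
\emph{Step 4: a long bar.} Let $D\subseteq C(L')$ be the subcomplex where $t_0+t_1\le N+pm$. Define a functional $\psi'$ on $D$ that equals $\psi$ on basis elements with $t_1<\sigma$, and is zero on the others.

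Consider a level $(t_0,t_1)$ with $t_0+t_1\le N+pm$. If $t_1<\sigma$, then $\psi'=\psi$ on the subcomplex of level at most $(t_0,t_1)$. If $t_1\ge\sigma$, then $\psi'=0$ on that subcomplex. Indeed, any basis element in it with second coordinate less than $\sigma$ has level at most $(N+pm-\sigma,\sigma)$, which is outside $E$ by~\eqref{eq:wall}.

It follows that $\psi'$ is a cocycle on $D$, with $\psi'(\xi_0)=1$ and $\psi'(\xi_1)=0$. So the cycle $\xi_0+\xi_1$ has total level at most $N$ and is not a boundary at total level $N+pm$. It is a boundary in $C(L')$, since both terms represent the bottom class.

Apply~\ref{G1} and~\ref{G3} to the last band. Up to a constant shift, the level for $K$ exceeds the total level for $L'$ by $0$ or $1$ on each state. We obtain a null-homologous cycle of level at most $N+1$ in a grid complex for $K$ that is not a boundary at level $N+pm$. Therefore
\begin{equation}\label{eq:long}
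\Ord_v(K)\ge pm=ph/10.
\end{equation}

\smallskip
\emph{Step 5: the K\"unneth exponent.} The group $\widehat{\HFK}(K)$ is the homology of a complex generated by Kauffman states, and the Maslov grading of a state is a sum of contributions $0$ or $\pm1$ from the crossings \cite[Theorem~1.2]{OSAlt}. Put the marked point away from the twist regions. In the twist region of a band, the strands are oppositely oriented, so the corners in its bigons contribute $0$. Every state assigns all but one of the crossings of this region to bigons.

The Maslov gradings therefore have absolute value $O(p^22^h)$. By~\eqref{eq:span},
\[
\lambda(K)\le h+2\log_2p+O(1)\le2h
\]
once $h$ is large in terms of $p$. Together with~\eqref{eq:long}, this gives $\Ord_v(K)\ge p\lambda(K)/20$. Finally, $\Ord_v(K)\to\infty$ as $m\to\infty$, while the width and the numbers $g_X$ stay bounded. So $\lambda(K)\to\infty$ by Theorem~\ref{thm:main}.
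\end{proof}

\end{document}
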